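# Bers' extremal problem for surfaces of infinite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every mapping class of every oriented surface of infinite type, we prove that the infimum of its quasiconformal dilatation over all complex structures is the square of the exponential growth rate of intersection numbers of curves. In particular, a big mapping class is quasiconformal on some Riemann surface if and only if this growth rate is finite. This makes the trichotomy of Basmajian and Chandran purely topological. We also show that no big mapping class group embeds in a Teichmüller modular group.

## 1. Introduction

Let $\Sigma$ be a connected oriented surface without boundary and let $\varphi\in\mathrm{MCG}(\Sigma)$. For a complex structure $X$ on $\Sigma$, let $K_X(\varphi)\in[1,\infty]$ be the infimum of the dilatations of quasiconformal self-maps of $X$ in the class $\varphi$. Bers' extremal problem is to determine
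$$K(\varphi)=\inf_X K_X(\varphi).$$
For surfaces of finite type, $K(\varphi)$ is the square of the largest stretch factor of $\varphi$ [B2, T].

### Previous results

A surface of infinite type has uncountably many Teichmüller spaces, and $\varphi$ need not preserve any of them. Basmajian and Chandran [BC] divide mapping classes into those that are *always*, *sometimes* and *never* quasiconformal. They identify the first type with the finitely supported classes. The other two types are distinguished only through their action on Teichmüller spaces, and are illustrated by infinite multitwists (using [Mt]) and by infinite products of pseudo-Anosov maps on disjoint subsurfaces.

Good complex structures have been constructed for special classes.

- Periodic classes [ACCL], and classes under which every curve wanders [BFT], are conformal for some structure.
- Sagman and Šarić [SŠ] realize $\varphi$ by an affine map when it reciprocally scales a filling pair of measured laminations of finite Dirichlet integral.

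On the topological side, Landry, Minsky and Taylor [LMT] identify the stretch factor of an atoroidal endperiodic map with the growth rate of intersection numbers. For a general class there is no Nielsen–Thurston normal form, and to our knowledge no criterion for $K(\varphi)<\infty$ was known.

### New results

From now on $\Sigma$ has infinite type. A *curve* is an isotopy class of simple closed curves bounding neither a disc nor a once-punctured disc, and $\mathcal S$ is the countable set of curves. Put
$$\lambda(\varphi;\alpha,\beta)=\limsup_{n\to\infty}\bigl(1+i(\varphi^n\alpha,\beta)\bigr)^{1/n},\qquad \lambda(\varphi)=\sup_{\alpha,\beta\in\mathcal S}\lambda(\varphi;\alpha,\beta)\in[1,\infty].$$
A complex structure is *of the first kind* if the limit set of its Fuchsian group is the whole circle. These are the geodesically complete structures of [BC].

**Theorem A.** *For every $\varphi\in\mathrm{MCG}(\Sigma)$,*
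$$K(\varphi)=\lambda(\varphi)^2 .$$
*More precisely:*

1. *$K_X(\varphi)\ge\lambda(\varphi)^2$ for every complex structure $X$.*
2. *If a real number $\Lambda$ exceeds $\lambda(\varphi;\alpha,\beta)$ for all $\alpha,\beta$, then $K_X(\varphi)\le\Lambda^2$ for some $X$ of the first kind.*

Thus $\log\lambda(\varphi)$ is the infimum of the translation lengths of $\varphi$ on the Teichmüller spaces it preserves.

**Corollary B.** *Relative to the geodesically complete structures, $\varphi$ is*

- *always quasiconformal if and only if it is finitely supported;*
- *sometimes quasiconformal if and only if it is not finitely supported and $\lambda(\varphi)<\infty$;*
- *never quasiconformal if and only if $\lambda(\varphi)=\infty$.*

*In the last case $\varphi$ is not quasiconformal for any complex structure.*

The first item is [BC, Theorem C]. The rest follows from Theorem A.

**Corollary C.**

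1. *$K(\varphi^n)=K(\varphi)^n$ for $n\ge1$. In particular, every root of a quasiconformal class is quasiconformal for some structure.*
2. *If $\varphi$ is tempered in the sense of [BFT], meaning that each sequence $i(\varphi^n\alpha,\beta)$ is bounded, then $K(\varphi)=1$.*
3. *If $\varphi$ is atoroidal and endperiodic with stretch factor $\lambda>1$ in the sense of [LMT], then $K(\varphi)=\lambda^2$.*
4. *Let $f$ be an orientation-preserving $C^\infty$ diffeomorphism of a closed surface $S$, and let $E$ be an infinite, compact, totally disconnected set with $f(E)=E$. The class $\varphi$ of $f$ on $S\setminus E$ satisfies $K(\varphi)\le e^{2h_{\rm top}(f)}$.*

It is shown in [BC] that $\mathrm{MCG}(\Sigma)$ is never isomorphic to the group $\mathrm{Mod}(X)$ of quasiconformal mapping classes of a Riemann surface $X$. A short independent argument gives more.

**Theorem D.** *For every Riemann surface $X$, there is no injective homomorphism $\mathrm{MCG}(\Sigma)\to\mathrm{Mod}(X)$.*

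We do not determine when the infimum in Theorem A is attained, and we do not construct invariant foliations.

### Outline

We give each curve a width that changes by a factor of at most $\Lambda$ under $\varphi$. We then glue together one rectangle for each crossing of two curves, as in Thurston's construction for two multicurves [T]. There are two difficulties.

First, three or more curves can be in minimal position in several ways, and we need a $\varphi$-invariant choice. It comes from a semi-algebraic fixed point argument modelled on Brumfiel's [Br] (§3).

Second, the curves are not locally finite. We must truncate the family, which destroys invariance, and then show that different truncations have the same conformal limit. For this we flatten the rectangles into planar parallelograms, in the spirit of [KS] (§4), and use Zhikov's method of averaging Lipschitz truncations, see [ZS] (§5).

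Finally, Bers' Nielsen extension [B1] makes the structure of the first kind (§6).

## 2. Preliminaries

### Proof of Theorem A(1)

Let $A,B\subset X$ be annuli of finite modulus with cores $\alpha,\beta$. Let $a,b$ be their harmonic height functions, with range $(0,1)$. Every level curve of $a$ meets every level curve of $b$ at least $i(\alpha,\beta)$ times, so
$$i(\alpha,\beta)\le\int_{A\cap B}|da\wedge db|\le(\operatorname{mod}A\cdot\operatorname{mod}B)^{-1/2}.$$
If $f$ is $K$-quasiconformal and represents $\varphi$, then $\operatorname{mod}f^n(A)\ge K^{-n}\operatorname{mod}A$. Hence $i(\varphi^n\alpha,\beta)=O(K^{n/2})$. ∎

Until the end of §6, $\Lambda$ is as in Theorem A(2).

### Widths

Choose representatives $\alpha_1,\alpha_2,\dots$ of the $\varphi$-orbits in $\mathcal S$. For $\gamma$ in the orbit of $\alpha_j$, let $|\gamma|=\min\{|n|:\gamma=\varphi^n\alpha_j\}$. By hypothesis there are $C_{jk}\ge1$ and $1\le\mu_{jk}<\Lambda$ such that
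$$i(\gamma,\delta)\le C_{jk}\,\mu_{jk}^{|\gamma|+|\delta|}$$
for $\gamma,\delta$ in the orbits of $\alpha_j,\alpha_k$. On the orbit of $\alpha_k$ define
$$w(\delta)=\varepsilon_k\Lambda^{-|\delta|},\qquad \varepsilon_k=2^{-k}\min_{j\le k}\frac{1-\mu_{jk}/\Lambda}{C_{jk}} .$$
Each orbit has at most two curves with a given value of $|\cdot|$. So for every $\gamma\in\mathcal S$,
$$\Lambda^{-1}\le \frac{w(\varphi\gamma)}{w(\gamma)}\le\Lambda,\qquad L(\gamma):=2\sum_{\delta\in\mathcal S}w(\delta)\,i(\gamma,\delta)<\infty. \tag{1}$$

For a finite set $\Gamma_0\subset\mathcal S$, write $\Gamma_N=\bigcup_{|n|\le N}\varphi^n\Gamma_0$ and $\Gamma_\infty=\bigcup_N\Gamma_N$. Summing geometric series gives $C$ and $q<1$, depending on $\Gamma_0$, with
$$\sum_{\gamma\in\Gamma_\infty\setminus\Gamma_N}\ \sum_{\delta\in\Gamma_\infty}w(\gamma)w(\delta)\,i(\gamma,\delta)\le Cq^N. \tag{2}$$
The same sum over all $\gamma,\delta\in\Gamma_\infty$ is finite.

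### Geometric representations

Fix a pants decomposition of $\Sigma$ and an auxiliary hyperbolic structure of the first kind. Identify the universal cover $\tilde\Sigma$ with a disc whose circle at infinity has length $2\pi$, and let $G$ be the deck group. Fix a representative $f$ of $\varphi$ and a lift $\tilde f$, and put $f_*(g)=\tilde fg\tilde f^{-1}$.

Exhaust $\Sigma$ by connected finite unions of pants, with fundamental groups $\pi_1\subset\pi_2\subset\cdots\subset G$. Call a representation $\pi_k\to\mathrm{Aut}(\mathbb D)$ *geometric* if there is an orientation-preserving equivariant homeomorphism $\tilde\Sigma\to\mathbb D$. Call a representation of $G$ geometric if it is geometric on every $\pi_k$. We use three standard facts.

**(G1)** If two free, properly discontinuous, orientation-preserving actions of $\pi_k$ on planes are related by an orientation-preserving equivariant embedding, then they are related by such a homeomorphism. Indeed, a compact core of the smaller quotient is a compact core of the larger.

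**(G2)** A limit of geometric representations is geometric. Indeed, upper bounds on the lengths of all closed curves confine the Fenchel–Nielsen coordinates of $\pi_k$ to a compact set, with boundary lengths allowed to vanish.

**(G3)** A geometric representation $\rho$ of $G$ is faithful, nonelementary and without elliptics, hence discrete. If it is of the first kind, then it is induced by an orientation-preserving homeomorphism $\Sigma\to\mathbb D/\rho(G)$. Indeed, the convex hulls of the limit sets of the $\rho(\pi_k)$ then exhaust $\mathbb D$, so the geodesic pants fill the quotient (compare [BŠ]).

We write $d$ for hyperbolic distance in $\mathbb D$.

## 3. Invariant arrangements of curves

For $\Gamma\subset\mathcal S$, let $\mathcal L(\Gamma)$ be the set of oriented geodesics in $\tilde\Sigma$ that cover curves of $\Gamma$. Let $I_\ell$ be the arc at infinity to the left of $\ell$. Two members of $\mathcal L(\mathcal S)$ with a common endpoint coincide up to orientation.

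An *arrangement* of a finite set $\Gamma$ consists of two disjoint smooth representatives of each curve, one for each orientation. Their lifts are called *lines* and are labelled by $\mathcal L(\Gamma)$. Let $H_\ell$ be the open side of the line $\ell$ facing $I_\ell$. We require that:

- crossings are transverse and there are no triple points;
- two lines meet at most once;
- $H_\ell\cap H_{\bar\ell}=\emptyset$, where $\bar\ell$ is the reverse of $\ell$.

Two lines cross exactly when their endpoints are linked.

The *type* of an arrangement records, for each crossing pair $\ell,\ell'$ and each third line $m$, whether $\ell\cap\ell'\in H_m$. The answer is forced unless $m$ crosses both lines. There are finitely many $G$-orbits of crossing pairs, and only finitely many lines cross both members of a given pair. So $\Gamma$ has finitely many types.

Each hyperbolic structure determines a type: push every oriented closed geodesic a small distance $\varepsilon$ to its left. To see that there are no triple points, note that for small $\varepsilon$ one could only arise from three concurrent geodesics. In the hyperboloid model centred at their common point, the push-offs project to distinct Euclidean lines tangent to a circle of radius $\sinh\varepsilon$. No three such lines meet. The type is therefore defined, and it is independent of small $\varepsilon$.

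**Lemma 3.1** (after Brumfiel). *Let $B$ be a contractible semi-algebraic set with a finite semi-algebraic partition, and let $\Phi:B\to B$ be continuous. Then for some $x$, the points $x$ and $\Phi(x)$ lie in the same piece.*

*Proof.* We may assume $B$ is bounded. By the triangulation theorem [BCR, Theorem 9.2.1], its closure has a finite triangulation in which each piece is a union of open simplices. Let $B_0$ be the full subcomplex of the barycentric subdivision spanned by the barycentres that lie in $B$. Then $B_0\subset B$.

Define a retraction $r:B\to B_0$ by deleting the barycentric coordinates of all other vertices of the subdivision and renormalizing. If $y$ lies in an open simplex $\sigma\subset B$ of the original triangulation, its coordinate at the barycentre of $\sigma$ is positive. So $r(y)$ is defined and lies in $\sigma$.

As a retract of $B$, the compact polyhedron $B_0$ is contractible. By the Lefschetz theorem, $r\Phi$ has a fixed point $x\in B_0$. Then $x=r(\Phi(x))$ lies in the same open simplex as $\Phi(x)$. ∎

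**Proposition 3.2.** *One can choose a type for every finite $\Gamma\subset\mathcal S$, compatibly with inclusions, so that $f$ carries the type of $\Gamma$ to the type of $\varphi\Gamma$.*

*Proof.* First fix $\Gamma$, and let $A$ be a connected finite union of pants containing it. Let $B$ be the space of Fenchel–Nielsen coordinates of $A$, including boundary lengths. In the variables $e^{\text{length}/2}$ and $e^{\text{twist}/2}$, it is a product of open half-lines. For $x\in B$, let $m_x$ be the hyperbolic structure on $\Sigma$ with these coordinates on $A$, all other lengths $1$, all other twists $0$, and cusps at the punctures.

By hyperbolic trigonometry, the holonomy of $A$ is given by matrices with entries semi-algebraic in $x$. The type of $\Gamma$ depends only on this holonomy, through finitely many semi-algebraic conditions. So types partition $B$ semi-algebraically.

Let $\Phi(x)$ be the $A$-coordinates of $f^*m_x$. This is continuous in $x$. Lemma 3.1 gives an $x$ for which $\Gamma$ has the same type for $m_x$ and for $f^*m_x$. Equivalently, $f$ carries the $m_x$-type of $\Gamma$ to the $m_x$-type of $\varphi\Gamma$.

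Apply this to finite sets increasing to $\mathcal S$. Pass to a subsequence of the resulting hyperbolic structures along which the type of each finite set is eventually constant. The eventual types have the required properties. ∎

We use these types from now on.

## 4. Flat surfaces

### Construction

Write $w_\ell$ for the width of the curve covered by $\ell$. An arrangement of $\Gamma$ cuts $\tilde\Sigma$ into *cells*: crossings, open edges and regions. To each cell associate a *dual face* of the product $\prod_{\ell\in\mathcal L(\Gamma)}[0,w_\ell]$, whose coordinates we denote by $u_\ell$:
$$u_\ell=w_\ell\ \text{ if the cell lies in }H_\ell,\qquad 0<u_\ell<w_\ell\ \text{ if it lies in }\ell,\qquad u_\ell=0\ \text{ otherwise.}$$

Distinct cells have distinct faces. Indeed, a path that crosses a line twice can be rerouted alongside that line with fewer crossings in total, so distinct regions are separated by a line. Cells on a line are distinguished by the lines crossing it. The union $R(\Gamma)$ of the faces is therefore the dual cell complex of the arrangement.

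The face dual to a crossing of $\ell$ and $\ell'$ is an oriented Euclidean $w_\ell\times w_{\ell'}$ rectangle, called a *tile*. By compatibility of types, every coordinate $u_m$ with $m\in\mathcal L(\mathcal S)$ is well defined on each tile. It is constant unless $m\in\{\ell,\ell'\}$. We may thus regard the same tile as lying in all sufficiently large $R(\Gamma)$.

Fix a base crossing, with tile $T_0$ and centre $o\in T_0$. Suppose $\Gamma$ contains its two curves. Let $Z(\Gamma)$ be the component of the union of the lines that contains the base crossing, together with the bounded regions it encloses. Let $G_\Gamma\subset G$ be its stabilizer, and let $D(\Gamma)$ be the union of the faces dual to its cells. We record four properties.

**(D1)** $D(\Gamma)$ is equivariantly homeomorphic to an open regular neighbourhood of $Z(\Gamma)$, which is a plane. It is a flat surface with isolated cone points and depends only on the type. The nonabelian free group $G_\Gamma$ acts on it freely, properly discontinuously and conformally, so it is conformally a disc. Every tile lies in $D(\Gamma)$ for large $\Gamma$, as one sees by adding curves that fill a large subsurface. In particular $\bigcup_\Gamma G_\Gamma=G$.

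**(D2)** The tiles along a line $\ell\subset Z(\Gamma)$ covering $\gamma$ form an embedded infinite Euclidean strip of width $w_\ell$. A generator of the stabilizer of $\ell$ translates this strip by at most $L(\gamma)$.

**(D3)** For $\Gamma\subset\Gamma'$, forgetting coordinates defines a map $p:R(\Gamma')\to R(\Gamma)$ that is $1$-Lipschitz on tiles. Over the face dual to a cell of $Z(\Gamma)$, each fibre is the finite complex dual to the subdivision of that cell, and so is contractible. Hence $p^{-1}D(\Gamma)\subset D(\Gamma')$, and $p$ is proper over $D(\Gamma)$. A proper surjection of polyhedra with contractible polyhedral fibres is a weak homotopy equivalence [Sm]. So the preimage of an open disc in $D(\Gamma)$ is a simply connected domain.

**(D4)** Suppose $D(\Gamma)$ and $D(\varphi\Gamma)$ are defined and $\tilde fT_0\subset D(\varphi\Gamma)$. By Proposition 3.2, the rule $u_{\tilde f\ell}/w_{\tilde f\ell}=u_\ell/w_\ell$ defines a homeomorphism $\tilde f:D(\Gamma)\to D(\varphi\Gamma)$ that conjugates $g$ to $f_*(g)$. By (1) it stretches each side of each tile by a factor in $[\Lambda^{-1},\Lambda]$. So it is $\Lambda^2$-quasiconformal.

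### Planar coordinates

The next lemma flattens pieces of $R(\Gamma)$. What matters is that the distortion is linear in the number of curves and independent of the number of lines.

**Lemma 4.1.** *Let $\Gamma$ consist of $n$ curves and let $\mathcal F\subset\mathcal L(\Gamma)$ be finite. Suppose that, for each $\ell\in\mathcal F$, both $I_\ell$ and its complement have length at least $c>0$. Then there are unit vectors $e_\ell\in\mathbb C$ with the following properties.*

1. *$|e_\ell\wedge e_{\ell'}|\ge\sin(c/2n)$ whenever $\ell,\ell'\in\mathcal F$ cross.*
2. *Put $\Pi(u)=\sum_{\ell\in\mathcal F}u_\ell e_\ell$. If $u,u'\in R(\Gamma)$ and $\Pi(u)=\Pi(u')$, then $u_\ell=u'_\ell$ for all $\ell\in\mathcal F$.*

*Proof.* Consider all intervals $J=(a,b)\subset\mathbb R$ that lift an arc $I_\ell$ with $\ell\in\mathcal F$, or its complementary arc. Let $\operatorname{mid}J$ be the midpoint. Write $(a,b)<(a',b')$ if $a<a'$ and $b<b'$. Complementation lifts to the order automorphism $\tau(a,b)=(b,a+2\pi)$, which adds $\pi$ to midpoints.

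Suppose $(a,b)<(a',b')$ come from the same curve. Since the curve is simple, their endpoints are unlinked, so $a'\ge b$ or $b'\ge a+2\pi$. Their midpoints then differ by at least $c/2$. Among any $n+1$ intervals, two come from the same curve. Thus every chain $J_0<\dots<J_k$ satisfies
$$\operatorname{mid}J_k-\operatorname{mid}J_0\ge \frac c2\Bigl\lfloor \frac kn\Bigr\rfloor .$$
It follows that
$$t(J)=\sup\Bigl\{\operatorname{mid}J_0+\frac{kc}{2n}\ :\ k\ge0,\ J_0<\dots<J_k=J\Bigr\}$$
is finite. By construction $t(\tau J)=t(J)+\pi$, and $J<J'$ implies $t(J')\ge t(J)+c/2n$.

Put $e_\ell=e^{it(J)}$, where $J$ is any lift of $I_\ell$. Two crossing lines have associated intervals with $J<J'<\tau J$. This proves (1).

For (2), suppose $\mathcal F'=\{\ell\in\mathcal F:u_\ell\ne u'_\ell\}$ is nonempty. Perturb points of the cells dual to $u,u'$ to points $x,y$ lying on no line. Since there are no triple points, we can do this so that each $\ell\in\mathcal F'$ separates $x$ from $y$, with $y\in H_\ell$ exactly when $u'_\ell>u_\ell$. Let $H'_\ell$ be the side containing $y$, and let $I'_\ell$ be its arc at infinity.

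We claim that the region $P$ of the lines $\mathcal F'$ containing $y$ is unbounded. Otherwise it is a polygon, with consecutive sides $s_i\subset\ell_i$. Let $r_i$ be the ray of $\ell_i$ that continues $s_i$ beyond $\ell_{i+1}$. The wedge $Y_i=H'_{\ell_i}\setminus\overline{H'_{\ell_{i+1}}}$ has boundary $r_i\cup s_{i+1}\cup r_{i+1}$. Each $r_i$ and each $s_i$ thus occurs twice among the boundaries of $P$ and the $Y_i$. So the number of these sets containing a generic point has constant parity. But this number is $1$ at $y$ and $0$ at $x$. The claim follows.

Hence the closed arcs $\overline{I'_\ell}$ have a common point. Disjoint lines separating $x$ from $y$ have nested sides $H'_\ell$, so any two of these arcs are equal or share no endpoint. Therefore the open arcs also have a common point $\eta$. By symmetry, the open complementary arcs have a common point $\xi$.

Choose lifts $J_\ell=(a_\ell,b_\ell)$ of $I'_\ell$ with $a_\ell<\eta<b_\ell<\xi<a_\ell+2\pi$. Then $J_{\ell'}<\tau J_\ell$ for all $\ell,\ell'\in\mathcal F'$. So the numbers $t(J_\ell)$ lie in an interval of length less than $\pi$, and
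$$\Pi(u')-\Pi(u)=\sum_{\ell\in\mathcal F'}|u'_\ell-u_\ell|\,e^{it(J_\ell)}\ne0 . \qquad ∎$$

## 5. Finitely many orbits of curves

Fix a finite set $\Gamma_0$ such that $D(\Gamma_0)$ contains $T_0$ and $\tilde fT_0$. Put $G_\infty=\bigcup_NG_{\Gamma_N}$. By (D4), $f_*G_\infty=G_\infty$.

**Proposition 5.1.** *There are a representation $\sigma:G_\infty\to\mathrm{Aut}(\mathbb D)$ and a $\Lambda^2$-quasiconformal homeomorphism $F$ of $\mathbb D$ such that:*

1. *$F\sigma(g)F^{-1}=\sigma(f_*g)$ for all $g\in G_\infty$.*
2. *$\sigma$ is geometric on every $\pi_k\subset G_\infty$.*
3. *There are constants $C_f$ and $C_g$ $(g\in G)$, independent of $\Gamma_0$, such that each of the inequalities $d(0,F(0))\le C_f$ and $d(0,\sigma(g)0)\le C_g$ holds once $\Gamma_0$ is sufficiently large.*

The proof compares the truncations $\Gamma_N$ and $\varphi\Gamma_N$. Let $\Delta_N$ denote either sequence, so that $\Gamma_{N-1}\subset\Delta_N\subset\Gamma_{N+1}$, and let $D_N=D(\Delta_N)$. In Steps 1–3, constants may depend on $\Gamma_0$ and on the index $j$ below, but never on $N$.

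### Step 1. An exhaustion

Choose relatively compact open discs $U^j\subset D(\Gamma_j)$ containing $o$, for $j\ge1$, such that:

- $p^{-1}(\overline{U^j})\subset U^{j+1}$;
- each compact subset of each $D(\Gamma_k)$ has its preimage inside $U^j$ for large $j$.

For $N>j$, let $U^j_N\subset D_N$ be the preimage of $U^j$. By (D3) it is a relatively compact simply connected domain.

Let $W^j$ be the disjoint union, over all tiles formed by two lines of $\mathcal L(\Gamma_\infty)$, of the parts that project into $U^j$. We use $W^j$ only as a measure space. Up to a null set, $U^j_N$ is the part of $W^j$ lying in tiles of $D_N$.

Only finitely many $G$-translates of $U^j$ meet $U^j$, so each $G$-orbit meets $W^j$ a bounded number of times. A pair of curves $\gamma,\delta$ gives $4i(\gamma,\delta)$ orbits of tiles. Hence (2) yields
$$\operatorname{area}W^j<\infty,\qquad\operatorname{area}(W^j\setminus U^j_N)\le Cq^N. \tag{3}$$

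Choose a Lipschitz function $\chi_j:D(\Gamma_{j+1})\to[0,1]$ that equals $1$ on $p^{-1}(U^j)$ and has compact support in $U^{j+1}$. By (3), its pullback to $U_N^{j+1}$ has bounded Dirichlet integral. By Grötzsch's theorem, a connected subset of a disc with bounded capacity has bounded hyperbolic diameter. Therefore
$$U^j_N\text{ has bounded diameter in the hyperbolic metric of }U^{j+1}_N. \tag{4}$$

### Step 2. Subsequential limits

Let $z_N:D_N\to\mathbb D$ be a conformal isomorphism with $z_N(o)=0$, and put $\rho_N(g)=z_Ngz_N^{-1}$. By (4) and the Schwarz lemma, $z_N(U^j_N)$ stays in a compact subset of $\mathbb D$. After passing to a subsequence:

- $z_N$ converges locally uniformly, on every tile that eventually lies in $D_N$, to a holomorphic map $z$ into $\mathbb D$;
- $\rho_N$ converges to a representation $\rho$ of $G_\infty$, and $\rho(g)\circ z=z\circ g$;
- for each $j$, the closure of $z_N(U^j_N)$ converges in the Hausdorff metric to a compact connected set $Q_j\subset\mathbb D$.

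*The map $z$ is injective on each tile.* Let $x$ be the centre of the tile, and let $g,g'$ generate the stabilizers of its two lines. Suppose $z$ were constant on the tile. The Koebe distortion theorem on the strips of (D2) would then give $z_N(gx)-z_N(x)\to0$, and likewise for $g'$. But $g$ and $g'$ do not commute, and $\rho_N$ is discrete and faithful. This contradicts the Margulis lemma. Injectivity now follows from Hurwitz's theorem.

In particular, $z_N(U^{j+1}_N)$ contains a fixed disc about $0$. By (4) and the Koebe theorems, it contains a Euclidean neighbourhood of $z_N(U^j_N)$ of radius independent of $N$. So $Q_j\subset\operatorname{int}Q_{j+1}$, and $\Omega=\bigcup_jQ_j$ is a domain with the following properties:

**(Ω1)** Each compact subset of $\Omega$ lies in $z_N(U^j_N)$ for some $j$ and all large $N$.

**(Ω2)** For each $j$, we have $z_N(U^j_N)\subset\Omega$ for all large $N$.

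These show that $\Omega$ is simply connected. It is $\rho$-invariant, since $gU^j_N\subset U^{j'}_N$ with $j'$ independent of $N$. Let $\psi:\Omega\to\mathbb D$ be a Riemann map with $\psi(0)=0$.

### Step 3. The limit does not depend on the truncation

**Lemma 5.2.** *Let $(\Omega,z)$ and $(\Omega',z')$ be two limits obtained in Step 2, each from either sequence of truncations. There is a conformal isomorphism $\theta:\Omega'\to\Omega$ with $\theta\circ z'=z$ on every tile.*

*Proof.* It suffices to find a holomorphic map $h:\Omega'\to\mathbb D$ with $h\circ z'=\psi\circ z$. Then $\theta=\psi^{-1}h$ is holomorphic, and the symmetric construction gives a map that is inverse to $\theta$ by the identity theorem.

Fix $j$. We will approximate $\psi\circ z$ on $W^j$ by almost holomorphic functions of finitely many coordinates $u_\ell$. Such functions make sense on all sufficiently large truncations.

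*(a) Planar coordinates.* Let $\mathcal F_N\subset\mathcal L(\Delta_N)$ be the finite set of lines whose coordinates are nonconstant on $U_N^{j+1}$. We check the hypothesis of Lemma 4.1 with $c$ independent of $N$.

The faces meeting $U^{j+1}$ are dual to finitely many bounded cells of the arrangement of $\Gamma_{j+1}$. We may ignore the fixed finite set of lines through the vertices of these cells. For any other $m\in\mathcal F_N$, each closed side of $m$ meets one of the cells. That side contains a vertex of the cell, because $m$ is unbounded and crosses every line at most once. A side containing the crossing $\ell\cap\ell'$ contains a ray of $\ell$ and a ray of $\ell'$. Its arc at infinity therefore contains two distinct points of a fixed finite set. This gives $c$.

Since $\#\Delta_N\le CN$, Lemma 4.1 gives a map $\Pi_N$ that embeds $U^{j+1}_N$ piecewise linearly as an open subset of $\mathbb C$. It satisfies
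$$\|D\Pi_N\|\le2\ \text{ on every tile},\qquad|\det D\Pi_N|\ge\frac1{CN}\ \text{ on }U^{j+1}_N. \tag{5}$$

*(b) Lipschitz truncation.* For large $N$, (Ω2) allows us to define $v_N=\chi_j\cdot(\psi\circ z_N)$ on $U_N^{j+1}$. This function has compact support, and $|v_N|\le1$. Its Dirichlet integral is bounded, because $\psi\circ z_N$ is a conformal embedding into $\mathbb D$.

Let $V_N=v_N\circ\Pi_N^{-1}$, extended by zero to $\mathbb C$. By (5), $\int|\nabla V_N|^2\le CN$. Let $M_N$ be the Hardy–Littlewood maximal function of $|\nabla V_N|$. The maximal theorem gives $\int M_N^2\le CN$, and a second use of (5) gives
$$\int_{U^j_N}(M_N\circ\Pi_N)^2\le CN^2. \tag{6}$$

We use the standard pointwise inequality (see [AF])
$$|V_N(x)-V_N(y)|\le C|x-y|\,\bigl(M_N(x)+M_N(y)\bigr).$$
It shows that the restriction of $V_N$ to $\{M_N\le2^s\}$ extends to a $C2^s$-Lipschitz function $V_{N,s}:\mathbb C\to\overline{\mathbb D}$. The gradients of $V_N$ and $V_{N,s}$ agree almost everywhere on that set.

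Choose $\kappa>0$ with $16^\kappa q<1$. Put $S=\lfloor\kappa N\rfloor$ and
$$b_N=\frac1S\sum_{s=S+1}^{2S}V_{N,s}\circ\Pi_N .$$
This is a Lipschitz function of finitely many coordinates, so it is defined on all of $W^j$. Also $|b_N|\le1$.

*(c) Energy bound.* At a given point, the sum of $2^s$ over the levels with $2^s<M_N$ is at most $2M_N$. Hence, almost everywhere on $U^j_N$,
$$|\nabla b_N|\le|\nabla v_N|+\frac CS\,M_N\circ\Pi_N .$$
On the rest of $W^j$ we have $|\nabla b_N|\le C4^S$. By (3) and (6),
$$\int_{W^j}|\nabla b_N|^2\le C+\frac{CN^2}{S^2}+C\,16^Sq^N ,$$
which is bounded independently of $N$.

Let $E_N$ be the union of $W^j\setminus U^j_N$ and the subset of $U^j_N$ where $M_N\circ\Pi_N>2^S$. Its area is at most $Cq^N+CN^24^{-S}$, which tends to $0$. Almost everywhere off $E_N$, we have $b_N=\psi\circ z_N$ and $\bar\partial b_N=0$. Therefore, in $L^2(W^j)$,
$$b_N\to\psi\circ z\ \text{ strongly},\qquad\bar\partial b_N\to0\ \text{ weakly}.$$
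By Mazur's lemma there are finite convex combinations $B_r$ of the $b_N$ such that $B_r\to\psi\circ z$ and $\bar\partial B_r\to0$, both strongly in $L^2(W^j)$.

*(d) Transfer to the second limit.* Use primes for objects belonging to the second limit. Let $O$ be a relatively compact subdomain of $\Omega'$ containing $0$. By (Ω1), we can take $j$ so large that $O\subset z'_N(U'^{\,j}_N)$ for large $N$.

Each $B_r$ depends on finitely many coordinates. So we can choose $N_r\to\infty$ in the second subsequence such that $B_r$ is a Lipschitz function on $D'_{N_r}$. Put
$$h_r=B_r\circ(z'_{N_r})^{-1}\quad\text{on }O.$$
These functions lie in $W^{1,2}_{\rm loc}(O)$ and satisfy $|h_r|\le1$. By conformal invariance,
$$\|\bar\partial h_r\|_{L^2(O)}\le\|\bar\partial B_r\|_{L^2(W^j)}\to0 .$$
By Weyl's lemma, a weak limit $h$ of the $h_r$ is holomorphic on $O$.

On each tile, $z'_N$ converges locally uniformly to a conformal embedding, and $B_r\to\psi\circ z$ on the part in $W^j$. Hence $h\circ z'=\psi\circ z$ on $W^j\cap(z')^{-1}(O)$. This determines $h$ near $0$, so the functions obtained for different $O$ and $j$ agree. They define a nonconstant holomorphic function on $\Omega'$ with $|h|\le1$. By the maximum principle it maps into $\mathbb D$. ∎

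### Step 4. Proof of Proposition 5.1

Along a common subsequence, let $(\Omega,z,\rho)$ be the limit for $\Gamma_N$ and $(\Omega',z',\rho')$ the limit for $\varphi\Gamma_N$. By (D4), the maps $z'_N\tilde fz_N^{-1}$ are $\Lambda^2$-quasiconformal homeomorphisms of $\mathbb D$. Their values at $0$ converge to $z'(\tilde fo)\in\mathbb D$. So a subsequence converges to a $\Lambda^2$-quasiconformal homeomorphism $F_0$, and
$$F_0\rho(g)F_0^{-1}=\rho'(f_*g).$$

The sets $\tilde f^{\pm1}U^j$ are relatively compact in $D(\varphi^{\pm1}\Gamma_j)$. So there is $j'$, independent of $N$, with $\tilde fU^j_N\subset U'^{\,j'}_N$ and $\tilde f^{-1}U'^{\,j}_N\subset U^{j'}_N$. Hence $F_0(\Omega)=\Omega'$.

The map $\theta$ of Lemma 5.2 satisfies $\theta\rho'(g)=\rho(g)\theta$ on $z'(T_0)$, and hence everywhere. Put
$$\sigma(g)=\psi\rho(g)\psi^{-1},\qquad F=\psi\,\theta F_0\,\psi^{-1}.$$
Then assertion (1) holds.

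For (2), let $\pi_k\subset G_\infty$. For large $N$, the restriction of $\rho_N$ to $\pi_k$ is geometric by (D1) and (G1). So is the restriction of $\rho$, by (G2). Applying (G1) to $\Omega\subset\mathbb D$ gives the same for $\sigma$.

For (3), note that $\sigma(g)0=\psi z(go)$ and $F(0)=\psi z(\tilde fo)$. Given a tile $T$, fix a finite chain of lines, each crossing the next, that leads from the base crossing to the crossing of $T$. Suppose $\Gamma_0$ contains the corresponding curves.

Then $o$ is joined to the centre of $T$ in $D_N$ by segments of the midlines of the corresponding strips. The number of periods spanned by each segment is bounded in terms of the chain alone. By (D2), the segments have length bounded independently of $N$ and $\Gamma_0$.

For each line $\ell$ of the chain, take the $w_\ell/4$-neighbourhood of its segment. It projects into a fixed compact subset of $D(\Gamma_0)$, so by (Ω2) the map $z_N$ sends it into $\Omega$ for large $N$. The Schwarz lemma now bounds the hyperbolic distance in $\Omega$ from $0$ to the image of the centre of $T$, in terms of the chain alone. Apply this to $T=gT_0$ and $T=\tilde fT_0$. ∎

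## 6. Proof of Theorem A(2)

Let $\mathcal P$ be the set of pairs $(\rho,F)$ in which $\rho$ is a geometric representation of $G$, the map $F$ is a $\Lambda^2$-quasiconformal homeomorphism of $\mathbb D$, and for all $g\in G$,
$$F\rho(g)F^{-1}=\rho(f_*g),\qquad d(0,\rho(g)0)\le C_g,\qquad d(0,F(0))\le C_f .$$
By (G2) and the compactness of normalized quasiconformal maps, $\mathcal P$ is compact. It is nonempty: apply Proposition 5.1 to sets $\Gamma_0$ increasing to $\mathcal S$ and take a diagonal subsequence.

Fix $g_0\ne1$ in $G$ and choose $(\rho,F)\in\mathcal P$ minimizing $d(0,\rho(g_0)0)$. This minimum is positive, since $\rho(G)$ acts freely. We claim that $\rho(G)$ is of the first kind.

Suppose not. Then the complement $O\subset\hat{\mathbb C}$ of the limit set is a connected hyperbolic domain properly containing $\mathbb D$. The group $\rho(G)$ acts on $O$ freely and properly discontinuously. By reflection, $F$ extends to a $\Lambda^2$-quasiconformal homeomorphism of $O$.

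Lift the inclusion $\mathbb D\subset O$ to the universal cover of $O$. This gives a holomorphic embedding $\iota:\mathbb D\to\mathbb D$ that is not onto, and we normalize it by $\iota(0)=0$. The maps $\rho(g)$ and $F$ have unique lifts $\hat\rho(g)$ and $\hat F$ with
$$\hat\rho(g)\,\iota=\iota\,\rho(g),\qquad\hat F\iota=\iota F .$$
The action $\hat\rho$ is free and properly discontinuous, so it is geometric by (G1). The map $\hat F$ is $\Lambda^2$-quasiconformal and conjugates $\hat\rho(g)$ to $\hat\rho(f_*g)$. Since $\iota$ strictly decreases hyperbolic distances, $(\hat\rho,\hat F)$ lies in $\mathcal P$ and contradicts minimality. This proves the claim.

By (G3), $X=\mathbb D/\rho(G)$ is a complex structure of the first kind on $\Sigma$. The map $F$ descends to a $\Lambda^2$-quasiconformal self-map of $X$ that induces the same outer automorphism as $\varphi$. It therefore acts on $\mathcal S$ as $\varphi$ does. Since $\mathrm{MCG}(\Sigma)$ acts faithfully on $\mathcal S$ [HMV], this map represents $\varphi$.

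This proves (2). Together with (1), it gives $K(\varphi)=\lambda(\varphi)^2$. ∎

## 7. Proofs of Corollary C and Theorem D

**Proof of Corollary C.** Since $i(\varphi^{nk+r}\alpha,\beta)=i\bigl((\varphi^n)^k\varphi^r\alpha,\beta\bigr)$, we have $\lambda(\varphi^n)=\lambda(\varphi)^n$. This gives (1). Statement (2) is immediate. Statement (3) follows from the theorem of [LMT] that the stretch factor equals $\max_{\alpha,\beta}\limsup_n i(\varphi^n\alpha,\beta)^{1/n}$.

For (4), fix a Riemannian metric on $S$ and smooth representatives of $\alpha,\beta$. The curve $\beta$ has a collar of positive width in $S\setminus E$, so $i(\varphi^n\alpha,\beta)\le C\operatorname{length}(f^n\alpha)$. By Yomdin's theorem [Y], these lengths have exponential growth rate at most $h_{\rm top}(f)$. Hence $\lambda(\varphi)\le e^{h_{\rm top}(f)}$. (Yomdin's theorem is used in a similar way in [BCW].) ∎

**Proof of Theorem D.** Suppose $\mathrm{MCG}(\Sigma)$ embeds in $\mathrm{Mod}(X)$. Then $\mathrm{Mod}(X)$ is uncountable, so $X$ has infinite type. The function $\|\cdot\|=\log K_X$ pulls back to a finite, symmetric, subadditive function on $\mathrm{MCG}(\Sigma)$.

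Choose a locally finite family of disjoint subsurfaces $S_{mn}\subset\Sigma$, for $m,n\in\mathbb N$, as follows:

- genus-two surfaces with one boundary component, if $\Sigma$ has infinite genus;
- otherwise four-punctured discs, if $\Sigma$ has infinitely many punctures;
- otherwise discs with a Cantor set removed.

Each $S_{mn}$ contains distinct disjoint curves $\alpha_{mn},\beta_{mn}$ and supports a mapping class $a_{mn}$ taking the first to the second. Write $\tau_\gamma$ for the Dehn twist about $\gamma$. For $s\in\mathbb Z^{\mathbb N}$ put
$$a_m=\prod_na_{mn},\qquad t_m(s)=\prod_n\tau_{\alpha_{mn}}^{s_n},\qquad c_m(s)=[t_m(s),a_m]=\prod_n\bigl(\tau_{\alpha_{mn}}\tau_{\beta_{mn}}^{-1}\bigr)^{s_n}.$$
Each $c_m$ is an injective homomorphism on $\mathbb Z^{\mathbb N}$.

Some $c_m$ has bounded image. Otherwise choose $s^m$ with $\|c_m(s^m)\|>m+2\|a_m\|$, and let $t=\prod_mt_m(s^m)$. Then $[t,a_m]=c_m(s^m)$, so $2\|t\|>m$ for every $m$, which is impossible.

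Thus $\mathrm{Mod}(X)$ has an uncountable subgroup $H$ on which $K_X$ is bounded. Choose a lift to $\mathbb D$ of each element of $H$. The Fuchsian group of $X$ is countable, so two distinct elements induce automorphisms that agree on a fixed pair of hyperbolic elements with different axes. Their quotient $h\ne1$ has a lift $\tilde h$ fixing four points of the limit set.

On the limit set, the iterates $\tilde h^n$ for $n\in\mathbb Z$ agree with uniformly quasiconformal maps fixing these four points. So they are equicontinuous there. Suppose $\tilde h$ moves a point $x$ of the limit set. Then $\tilde h^n(x)$ converges monotonically, so $\tilde h^n(x)$ and $\tilde h^{n+1}(x)$ become arbitrarily close. Applying $\tilde h^{-n}$ contradicts equicontinuity. Hence $\tilde h$ fixes the limit set pointwise, and $h=1$. This is a contradiction. ∎
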